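\documentclass[11pt,twoside,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\def\rr{{\mathbb R}}\def\rn{{\mathbb R^n}}\def\zz{{\mathbb Z}}\def\cc{{\mathbb C}}
\def\ee{{\mathbb E}}
\def\ca{{\mathcal A}}\def\cb{{\mathcal B}}\def\cd{{\mathcal D}}\def\cg{{\mathcal G}}
\def\cl{{\mathcal L}}\def\cm{{\mathcal M}}\def\cs{{\mathcal S}}
\def\fm{{\mathfrak m}}\def\fs{{\mathfrak S}}
\def\ls{\lesssim}\def\gs{\gtrsim}\def\At{{A^{\rm t}}}
\def\Re{\operatorname{Re}}
\newcommand{\br}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large Compensated Integrability in Convex Cones and Singular Integral
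Characterizations of Anisotropic Hardy Spaces
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 42B30, 35E20;
Secondary 42B25, 42B20, 42B35.
\endgraf{\it Key words and phrases.} wave cone, higher integrability, expansive matrix,
(mixed-norm) Hardy space, Littlewood--Paley function, Riesz transform.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\begin{minipage}{13.5cm}
{\small{\bf Abstract}\quad
Let $\cl$ be a homogeneous differential operator with constant coefficients and $K$ a closed
convex cone which meets the wave cone of $\cl$ only at the origin. In this article, by first
proving a Littlewood--Paley estimate for cone-valued functions, we show that a $K$-valued
measure $\mu$ such that $\cl\mu$ is a measure belongs locally to $L^q$, where $q>1$ depends
only on $\cl$ and $K$. The aperture of $K$ is not restricted. The same estimate determines,
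for any expansive matrix $A$, the smooth $A$-homogeneous systems $m$ of Fourier multipliers
that characterize the anisotropic Hardy space $H^1_A(\rn)$: they are those for which $m(\xi)$
and $m(-\xi)$ are linearly independent at every $\xi\ne0$. Such systems also characterize
$H^p_A(\rn)$ and, for diagonal $A$, the mixed-norm Hardy spaces, down to an exponent below
$1$. All smaller exponents are reached by suitable larger finite systems. Applications are
given to anisotropic Riesz transforms, to BMO and to functions of bounded variation.}
\end{minipage}\end{center}

\section{Introduction}\label{s1}

The real-variable theory of Hardy spaces began with a gain of integrability: if a function
and its Riesz transforms are integrable, then so is its maximal function; see
\cite{sw60,fs72}. Later, Coifman et al. \cite{clms} found that the same spaces govern
compensated compactness. This article concerns two problems in which a linear constraint is
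expected to prevent concentration in $L^1$.

The first one comes from partial differential equations. Let
\begin{equation}\label{1e1}
\cl:=\sum_{|\alpha|=l}L_\alpha\partial^\alpha,\qquad
\cl(\xi):=\sum_{|\alpha|=l}L_\alpha\xi^\alpha,\qquad
\Lambda_\cl:=\bigcup_{\xi\in\rn\setminus\{0\}}\ker\cl(\xi)\subset\rr^d,
\end{equation}
where $l\ge1$ and the $L_\alpha$ are real $d'\times d$ matrices. Extending the rank-one
theorem of Alberti \cite{a93}, De Philippis and Rindler \cite{dr16} proved that the polar of
the singular part of an $\cl$-free measure lies in the \emph{wave cone} $\Lambda_\cl$. Thus
an $\cl$-free measure with values in a closed cone $K$ satisfying $K\cap\Lambda_\cl=\{0\}$
is absolutely continuous. This statement is qualitative. If $K$ is convex, so that the
constraint survives averaging, one expects a quantitative gain. Serre \cite{se18} obtained
one for the divergence of positive symmetric matrices. Arroyo-Rabasa et al. \cite{adhrs}
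obtained one for general operators by a perturbation argument, which applies to narrow
cones, and conjectured a range of exponents independent of the cone. Guerra et al.
\cite{grs} disproved that conjecture, showed that the gain depends on the cone, and treated
particular cones for operators such as the divergence and the curl. To the best of our
knowledge, the following basic question has remained open.
\begin{enumerate}
\item[(Q1)] Does every closed convex cone $K$ with $K\cap\Lambda_\cl=\{0\}$ produce some gain
of integrability?
\end{enumerate}

On the other hand, one may ask which singular integrals can replace the Riesz transforms in
the description of $H^1(\rn)$. For smooth multipliers $m=(m_1,\ldots,m_d)$ homogeneous of
degree zero, Janson \cite{j77} showed that $m(\xi)$ and $m(-\xi)$ must be linearly
independent. Uchiyama \cite{u82} proved the converse by a constructive decomposition of BMO
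and, in \cite{u84}, reached exponents slightly below $1$. Christ and Geller \cite{cg84}
carried his construction to $H^1$ on homogeneous groups, which covers diagonal dilations of
$\rn$. For nonisotropic $H^p$ spaces, special systems had been found by Coifman and Dahlberg
\cite{cd79}, following Carleson \cite{c76}. Meanwhile, the parabolic Hardy spaces of
\cite{ct75} were generalized by Bownik \cite{b03} to any expansive matrix $A$, and by
Cleanthous et al. \cite{cgn17} to mixed norms. These spaces have maximal function, atomic and
Littlewood--Paley characterizations; see \cite{b03,b07,hlyy19,hlyy20}. However, we know of no
answer to the following question for a general $A$, which may have Jordan blocks, or for
anisotropic mixed norms.
\begin{enumerate}
\item[(Q2)] Which finite systems of singular integrals characterize these Hardy spaces?
\end{enumerate}

In this article, we answer (Q1) positively for every $\cl$ and $K$. For (Q2), we show that
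Janson's condition is necessary and sufficient for $H^1_A(\rn)$, whatever $A$ is, and that it
is sufficient for $H^p_A(\rn)$ and for the mixed-norm spaces when the exponents exceed some
$r<1$. We also construct systems that work for arbitrarily small exponents.

Our starting point is the Littlewood--Paley scheme of Huang et al. \cite{hlyy19}. There the
grand maximal function is compared with the $g$-function through Peetre maximal functions and
the Fefferman--Stein vector-valued inequality, and distributions are decomposed along the level
sets of a square function. Here that comparison is used to close an a priori estimate. We
bound the square of the $g$-function pointwise by the grand maximal function times the total
defect in the triangle inequality along a chain of averages. The defects telescope in $L^1$,
and the comparison lets us absorb the maximal function.

The rest of the article is arranged in the following way.

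Section \ref{s2} recalls the Hardy spaces under consideration and puts their
Littlewood--Paley theory into a local weighted form (see Lemma \ref{2l4} below).

Section \ref{s3} contains the estimate for cone-valued functions (see Theorem \ref{3t1}
below). Exploiting the defect in the triangle inequality goes back to Janson's work on
martingales \cite{j77}; it also underlies \cite{asw21} and the heat flow argument of Stolyarov
\cite{s22}.

In Section \ref{s4}, we combine this estimate with the reverse weak type inequality of Stein
\cite{s69} and answer (Q1), in both an anisotropic and a classical form (see Theorems
\ref{4t1} and \ref{4t2} below).

Section \ref{s5} deals with (Q2) (see Theorems \ref{5t1} and \ref{5t2} below). To pass below
the exponent $1$, we truncate along level sets as in \cite{fj90,hlyy19}, in the spirit of
Bourgain's $K$-closedness argument \cite{bo92} and of the stability theorems in \cite{km98}.
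Necessity follows Janson's use of Riesz products, and small exponents are treated by analytic
martingales (see \cite{g88}).

Section \ref{s6} collects some applications.

We end this section with our notation. We write $f\ls g$ if $f\le Cg$ with $C$ independent of
the functions involved, and $f\sim g$ if $f\ls g\ls f$. We put $\br{x}:=1+|x|$ and
$\|\cdot\|_q:=\|\cdot\|_{L^q(\rn)}$. The Schwartz class is $\cs$, and
$\widehat f(\xi):=\int f(x)e^{-2\pi ix\cdot\xi}\,dx$. The \emph{spectrum} of $f$ is the support
of $\widehat f$, and $m(D)$ is the Fourier multiplier with symbol $m$. Finally, $\cb$ denotes
the class of bounded functions with compact spectrum. Functions may be vector-valued.

\section{Preliminaries}\label{s2}

Let $A$ be an \emph{expansive matrix}, that is, a real $n\times n$ matrix whose eigenvalues
have modulus greater than $1$, and let $\At$ be its transpose. After a linear change of
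variables, which is not needed for diagonal $A$, we may assume that $\sigma:=\|A^{-1}\|<1$;
use the norm $(\sum_{j\ge0}|A^{-j}x|^2)^{1/2}$. Let $b:=|\det A|$, let $B_0$ be the unit
ball, and put $B_k:=A^kB_0$ and $\varphi_k:=b^{-k}\varphi(A^{-k}\cdot)$ for $k\in\zz$. Let
$$Mh(x):=\sup_{k\in\zz}\frac1{|B_k|}\int_{x+B_k}|h|,\qquad M_rh:=[M(|h|^r)]^{1/r},\qquad
\nu:=\frac{\log b}{\log(1/\sigma)}\ge n.$$
Since $|v|\ge\sigma^{-j}$ outside $B_j$ when $j\ge0$, we have, for $\tau>\nu$ and $k\in\zz$,
\begin{equation}\label{2e1}
\int_\rn|h(x-A^kv)|\br{v}^{-\tau}\,dv\ls Mh(x).
\end{equation}
For $N\in\mathbb N$, let $\|\varphi\|_{\cs_N}:=\sup_{|\alpha|\le N}\sup_x\br{x}^N
|\partial^\alpha\varphi(x)|$. The \emph{grand maximal function} and its local version are
$$\cm f:=\cm_Nf:=\sup_{\|\varphi\|_{\cs_N}\le1}\,\sup_{k\in\zz}|\varphi_k*f|,\qquad
\fm f:=\sup_{\|\varphi\|_{\cs_N}\le1}\,\sup_{k\le0}|\varphi_k*f|.$$
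The order $N$ is always taken sufficiently large in terms of the exponents involved.

\begin{definition}\label{2d1}
Throughout, $X$ is one of the following spaces:
\begin{enumerate}
\item[(a)] $L^p(\rn)$ with $p\in(0,\infty)$, where $A$ is arbitrary and $p_-:=p$;
\item[(b)] the mixed-norm space $L^{\vec p}(\rn)$ with $\vec p\in(0,\infty)^n$, where
$A:={\rm diag}(2^{a_1},\ldots,2^{a_n})$, $a_i\ge1$, and $p_-:=\min_ip_i$.
\end{enumerate}
The Hardy space $H_X$ consists of all $f\in\cs'$ with $\|f\|_{H_X}:=\|\cm f\|_X<\infty$. It is
the space $H^p_A(\rn)$ of \cite{b03} in case (a) and the space $H^{\vec p}_{\vec a}(\rn)$ of
\cite{cgn17} in case (b).
\end{definition}

Fix a real even $\chi\in\cs$ with $\widehat\chi=1$ on $\{|\xi|\le1\}$ and $\widehat\chi=0$ on
$\{|\xi|\ge2\}$, and let $\widehat\psi:=\widehat\chi-\widehat\chi(\At\cdot)$. Put
$$\Delta_0f:=\chi*f\quad\text{and}\quad\Delta_kf:=\psi_k*f\ \text{ for }k<0,
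\quad\text{so that}\quad f=\sum_{k\le0}\Delta_kf.$$
Let $R:=3\|A\|$. Choose $\widetilde\chi,\widetilde\psi\in\cs$ with spectra in $\{|\xi|\le R\}$ and
$\{R^{-1}\le|\xi|\le R\}$, respectively, such that $\widetilde\chi*\chi=\chi$ and
$\widetilde\psi*\psi=\psi$. They define operators $\widetilde\Delta_k$ with
$\widetilde\Delta_k\Delta_k=\Delta_k$.

The next lemma lists the known results that we need. For case (a), see \cite{b03,bh06,b07};
for case (b), see \cite{ba75,hlyy19,hlyy20}.

\begin{lemma}\label{2l1}
\begin{enumerate}
\item[{\rm(i)}] If $r<p_-$, then $\|M_rh\|_X\ls\|h\|_X$. If also $r<2$, then
$$\Big\|\Big[\sum_k(M_rh_k)^2\Big]^{1/2}\Big\|_X\ls\Big\|\Big(\sum_k|h_k|^2\Big)^{1/2}\Big\|_X.$$
\item[{\rm(ii)}] If $f\in H_X$, or if $f\in L^s$ for some $s\in(1,\infty)$, then
$\|f\|_{H_X}\sim\|(\sum_{k\in\zz}|\psi_k*f|^2)^{1/2}\|_X$. Moreover, $H^s_A(\rn)=L^s(\rn)$ for
$s\in(1,\infty)$.
\end{enumerate}
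\end{lemma}

We now fix some auxiliary parameters: a number $r_0\in(0,1/4]$, which may be taken as small as
we wish, an integer $\gamma>\nu/r_0$, and $L>\gamma+\nu/r_0$. We take $N>L+n$ so large that
Lemma \ref{2l1}(ii) holds for $\cm_{N-\gamma}$ whenever $p_->r_0$. Choose $0\le\zeta\in\cs$
with integral $1$ and spectrum in $\{|\xi|\le1/(2R)\}$, and let $w:=\zeta*\br{\cdot}^{-\gamma}$.
Then $w$ has spectrum in the same ball, and
\begin{equation}\label{2e2}
w(x)\sim\br{x}^{-\gamma},\qquad|\partial^\alpha w|\ls w,\qquad w(x)\ls\br{x-y}^\gamma w(y).
\end{equation}
The \emph{Peetre maximal function} is $P_kh(x):=\sup_{v}|h(x-A^kv)|\br{v}^{-L}$. If $\Theta$
ranges over a bounded subset of $\cs$ and $|j-k|\ls1$, then
\begin{equation}\label{2e3}
P_j(\Theta_j*h)\ls P_kh.
\end{equation}
For $\delta\in(0,1]$, let $M^\delta_r$ be defined as $M_r$ with the balls $\delta^{-1}B_k$. By
scaling, Lemma \ref{2l1}(i) holds for $M_r^\delta$ on $L^p$ with constants independent of
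$\delta$.

\begin{lemma}\label{2l2}
Let $E:=\delta^{-1}A^k$, and let $h$ be a bounded function such that $h(E\cdot)$ has spectrum in
$\{|\xi|\le R\}$. Put $h^*(x):=\sup_t|h(x-Et)|\br{t}^{-L}$. Then $h^*\ls M^\delta_{r_0}h$. If
$\|E\|\le1$, then also $wh^*\ls M^\delta_{r_0}(wh)$. The constants do not depend on $\delta$
and $k$.
\end{lemma}

\begin{proof}
Let $U(t):=h(x-Et)$. Apply Nikol'ski\u\i's inequality $\|V\|_\infty\ls\|V\|_{r_0}$ to
$V:=\chi(\cdot-t)U$, where we use any fixed dilate or translate of $\chi$ that does not vanish
at $0$. This gives
$$|U(t)|^{r_0}\ls\int|U(s)|^{r_0}\br{t-s}^{-Lr_0}\,ds,\quad\text{and hence}\quad
[h^*(x)]^{r_0}\ls\int|U(s)|^{r_0}\br{s}^{-Lr_0}\,ds.$$
If $\|E\|\le1$, then $w(x)\ls\br{s}^\gamma w(x-Es)$. Both claims follow from \eqref{2e1},
because $(L-\gamma)r_0>\nu$.
\end{proof}

Let $\fs$ be the class of matrix-valued $m\in C^\infty(\rn\setminus\{0\})$ such that
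$\{m((\At)^k\cdot)\}_{k\in\zz}$ is bounded in $C^\infty(\rn\setminus\{0\})$. It contains every
smooth symbol that is invariant under a power of $\At$.

\begin{lemma}\label{2l3}
If $m\in\fs$, $s\in(1,\infty)$ and $f\in L^s$, then $\|m(D)f\|_s\ls\|f\|_s$ and
$\|m(D)f\|_X\ls\|m(D)f\|_{H_X}\ls\|f\|_{H_X}$.
\end{lemma}

\begin{proof}
Take $r_0<p_-$. By \eqref{2e3} and Lemma \ref{2l2},
\begin{equation}\label{2e4}
|\psi_k*m(D)f|\ls P_k(\psi_k*f)\ls M_{r_0}(\psi_k*f).
\end{equation}
Now apply Lemma \ref{2l1}, first on $L^s$ and then on $X$.
\end{proof}

A sequence $\{h_k\}_{k\le0}\subset\cb$ with finitely many nonzero terms is called
\emph{admissible} if $h_0$ has spectrum in $\{|\xi|\le R\}$ and, for $k<0$, $h_k$ has spectrum in
$(\At)^{-k}\{R^{-1}\le|\xi|\le R\}$.

\begin{lemma}\label{2l4}
Let $q\in(r_0,\infty)$ and let $\{h_k\}_{k\le0}$ be admissible. Then
$$\Big\|w\sum_kh_k\Big\|_q\ls\Big\|w\,\fm\Big(\sum_kh_k\Big)\Big\|_q
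\ls\Big\|w\Big[\sum_k(P_kh_k)^2\Big]^{1/2}\Big\|_q\ls\Big\|w\Big(\sum_k|h_k|^2\Big)^{1/2}\Big\|_q.$$
\end{lemma}

\begin{proof}
The first inequality is clear, and the last one follows from Lemmas \ref{2l2} and \ref{2l1}(i).
For the middle one, note that $\fm h_0\ls P_0h_0$, since $N>L+n$. Let $h:=\sum_{k<0}h_k$. For
$k\le0$ and $\|\varphi\|_{\cs_N}\le1$, we have
$$w(x)\,\varphi_k*h(x)=\widetilde\varphi_k*(wh)(x),\qquad\text{where}\quad
\widetilde\varphi(v):=\frac{\varphi(v)w(x)}{w(x-A^kv)}.$$
By \eqref{2e2}, $\|\widetilde\varphi\|_{\cs_{N-\gamma}}\ls1$. Thus
$w\,\fm h\ls\cm_{N-\gamma}(wh)$. The function $wh_k\in L^2$ has spectrum in
$(\At)^{-k}\{(2R)^{-1}\le|\xi|\le2R\}$. So $\psi_j*(wh_k)=0$ unless $|j-k|\ls1$, and in that case
$|\psi_j*(wh_k)|\ls wP_kh_k$. Lemma \ref{2l1}(ii), applied to $wh$, completes the proof.
\end{proof}

\section{A Littlewood--Paley estimate for cone-valued functions}\label{s3}

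Let $K\ne\{0\}$ be a closed convex cone in $\cc^d$, viewed as a real vector space. The case
$K=\cc^d$ is allowed.

\begin{definition}\label{3d1}
A symbol $\ca\in\fs$ with values in $\cc^{d'\times d}$ is \emph{nondegenerate on $K$} if
$$\inf\{|\ca(\xi)e|+|\ca(-\xi)e|:\ \xi\ne0,\ e\in K,\ |e|=1\}>0.$$
\end{definition}

For $G\in\cb$ with values in $\cc^d$, let
$$\cg G:=\Big[\sum_{k\le0}(P_k\Delta_kG)^2\Big]^{1/2}\quad\text{and}\quad
\cd G:=\Big\{\sum_{k<0}[P_k(\ca(D)\Delta_kG)]^2\Big\}^{1/2}.$$
Both operators are sublinear, both functions are bounded, and $\cd G\ls\cg G$ by \eqref{2e3}.
All our results, except Theorems \ref{5t1}(ii) and \ref{5t2}, rest on the following estimate.

\begin{theorem}\label{3t1}
Let $\ca$ be nondegenerate on $K$. Then every $K$-valued $G\in\cb$ satisfies
\begin{equation}\label{3e1}
\|w\,\fm G\|_1\ls\|w\,\cg G\|_1\ls\|wG\|_1+\|w\,\cd G\|_1.
\end{equation}
The constants can be chosen the same for all the symbols $\ca((\At)^j\cdot)$, $j\in\zz$.
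\end{theorem}

\begin{proof}
The first inequality is contained in Lemma \ref{2l4}. We prove the second one in four steps.

\emph{Step 1.} Here we recover a Littlewood--Paley piece from the components orthogonal to a
direction in $K$. For a unit vector $e\in K$ and $z\in\cc^d$, let
$z^\perp:=z-(\Re\langle z,e\rangle)e$. Define the row-valued symbol
$$\beta_e(\xi):=\frac{2[\ca(\xi)e]^*}{|\ca(\xi)e|^2+|\ca(-\xi)e|^2},$$
where $^*$ denotes the conjugate transpose. These symbols lie in $\fs$, uniformly in $e$. The
scalar symbol $\beta_e\ca e$ is real and its even part equals $1$. Hence, for any real-valued
$h\in\cb$ with spectrum away from the origin, $\Re[\beta_e(D)\ca(D)(he)]=h$.

Let $H\in\cb$ and $k<0$. Apply this identity to $h:=\psi_k*\Re\langle H,e\rangle$, for which
$he=\psi_k*H-\psi_k*H^\perp$. We obtain
$$\psi_k*H=\psi_k*H^\perp-e\Re[\beta_e(D)\ca(D)\psi_k*H^\perp]+e\Re[\beta_e(D)\ca(D)\psi_k*H].$$
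The kernels of the symbols $\widehat\psi$ and $(\beta_e\ca)((\At)^j\cdot)\widehat\psi$, with
$j\in\zz$ and $e$ as above, form a bounded subset of $\cs$. So they are dominated by a single
bounded, rapidly decreasing function $\varrho$. Let $\kappa$ be the multiple with integral $1$ of
$$\sum_{j\ge0}\Big[\sup_{|v|\ge2^j-1}\varrho(v)\Big]e^{-|x|^2/4^j}.$$
Then $\kappa\in\cs$ is even, $\kappa>0$, $\widehat\kappa>0$ and $\varrho\ls\kappa$. Consequently,
for every $x$ and every unit vector $e\in K$,
\begin{equation}\label{3e2}
|\psi_k*H(x)|\ls\kappa_k*|H^\perp|(x)+|\beta_e(D)\ca(D)\psi_k*H(x)|.
\end{equation}

\emph{Step 2.} Here we build a chain of averages. Let $\Phi$ be the density of
$\sum_{j<0}A^jY_j$, where the random vectors $Y_j$ are independent with density $\kappa$. This
sum has moments of all orders, so $\Phi$ is the convolution of $\kappa_{-1}$ with a probability
measure having moments of all orders. Thus $\Phi\in\cs$. Moreover, $\Phi$ is even,
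$\widehat\Phi=\prod_{j<0}\widehat\kappa((\At)^j\cdot)>0$, and $\Phi_{k+1}=\kappa_k*\Phi_k$.
Put
$$G_k:=\Phi_k*G\quad\text{and}\quad\Gamma_k:=\kappa_k*|G_k|-|G_{k+1}|\ge0.$$
By convexity, each $G_k$ is $K$-valued. We claim that
\begin{equation}\label{3e3}
\Big\|w\sum_{k<0}\Gamma_k\Big\|_1\ls\|wG\|_1.
\end{equation}
Let $\omega_0:=w$ and $\omega_k:=\kappa_k*\omega_{k+1}$ for $k<0$. Each $\omega_k$ is the
convolution of $w$ with a probability measure whose first moment is bounded independently of
$k$. So $\omega_k\gs w$ by \eqref{2e2}. Also, $\Phi_k*\omega_k=\Phi*w\ls w$. Since
$\int\Gamma_k\omega_{k+1}=\int|G_k|\omega_k-\int|G_{k+1}|\omega_{k+1}$, we have, for any $j<0$,
$$\sum_{k=j}^{-1}\int\Gamma_k\omega_{k+1}\le\int|G_j|\omega_j\le\int|G|(\Phi_j*\omega_j)\ls\int|G|w.$$
This proves \eqref{3e3}.

\emph{Step 3.} Here we prove the pointwise estimate. Fix $x$ and $k<0$. Choose a unit vector
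$e\in K$ with $G_{k+1}(x)=|G_{k+1}(x)|e$. Then
$$\Gamma_k(x)=\kappa_k*\big(|G_k|-\Re\langle G_k,e\rangle\big)(x).$$
Since $|z^\perp|^2\le2|z|(|z|-\Re\langle z,e\rangle)$, the Cauchy--Schwarz inequality gives
$$[\kappa_k*|G_k^\perp|(x)]^2\le2\,\Gamma_k(x)\,\kappa_k*|G_k|(x).$$
We have $\|\Phi(\cdot-v)\|_{\cs_N}\ls\br{v}^N$, so $|G_k(x-A^kv)|\ls\br{v}^N\fm G(x)$. Therefore
$\kappa_k*|G_k|(x)\ls\fm G(x)$. Next, by \eqref{2e3},
$$|\beta_e(D)\ca(D)\psi_k*G_k(x)|\ls P_k(\ca(D)\Delta_kG)(x).$$
Using \eqref{3e2} with $H:=G_k$ and summing in $k$, we conclude that
\begin{equation}\label{3e4}
\Big(\sum_{k<0}|\psi_k*G_k|^2\Big)^{1/2}\ls(\fm G)^{1/2}\Big(\sum_{k<0}\Gamma_k\Big)^{1/2}+\cd G.
\end{equation}

\emph{Step 4.} Here we absorb the maximal function. As $\widehat\Phi$ does not vanish,
\eqref{2e3} gives $P_k\Delta_kG\ls P_k(\psi_k*G_k)$ for $k<0$. Also,
$\|w\Delta_0G\|_1\ls\|wG\|_1$. Apply Lemma \ref{2l4} to the sequence consisting of $\Delta_0G$ and
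the functions $\psi_k*G_k$. Together with \eqref{3e4}, \eqref{3e3} and the first inequality in
\eqref{3e1}, it yields
$$\|w\,\cg G\|_1\ls\|wG\|_1+\|w\,\cg G\|_1^{1/2}\|wG\|_1^{1/2}+\|w\,\cd G\|_1.$$
The left side is finite, so \eqref{3e1} follows. None of the choices above changes when $\ca$
is replaced by $\ca((\At)^j\cdot)$.
\end{proof}

\section{Compensated integrability in convex cones}\label{s4}

This section answers (Q1). We state an anisotropic global estimate first, and then its local
form for differential operators.

\begin{theorem}\label{4t1}
Let $K\subset\cc^d$ be a closed convex cone containing no line, and let $\ca\in\fs$ be
nondegenerate on $K$. Then there exists $q_0>1$ such that, for any $q\in(1,q_0)$ and any
$K$-valued $G\in L^q(\rn)$,
$$\|G\|_q\le C_q\|\ca(D)G\|_q.$$
\end{theorem}

A vector measure $\mu$ is called \emph{$K$-valued} if $d\mu/d|\mu|\in K$ holds
$|\mu|$-almost everywhere.

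\begin{theorem}\label{4t2}
Let $\cl$ be as in \eqref{1e1}, and let $K\subset\rr^d$ be any closed convex cone with
$K\cap\Lambda_\cl=\{0\}$. Then there exists $q_0>1$, depending only on $\cl$ and $K$, with the
following property. Let $q\in(1,q_0)$, let $U'\Subset U\subset\rn$ be open, and let $\mu$ be a
finite $K$-valued measure on $U$ with $\cl\mu\in W^{-l,q}(U)$. Then $\mu\in L^q(U')$ and
$$\|\mu\|_{L^q(U')}\le C\big[|\mu|(U)+\|\cl\mu\|_{W^{-l,q}(U)}\big],$$
where $C$ is independent of $\mu$. Likewise, if $\cl\mu$ is a finite measure, then
$\|\mu\|_{L^q(U')}\le C[|\mu|(U)+|\cl\mu|(U)]$.
\end{theorem}

\begin{remark}\label{4r1}
The hypothesis on $K$ in Theorem \ref{4t2} is necessary. Indeed, if $0\ne e\in K$ and
$\cl(\xi)e=0$, then $e$ times the surface measure on $\xi^\perp$ is $K$-valued, $\cl$-free and
singular. No rank condition is imposed on $\cl$. We do not determine the best $q_0$, which
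depends on $K$ by \cite{grs}.
\end{remark}

We need a form of the reverse weak type inequality of \cite{s69}. Fix an integer $j_0\ge1$ such
that $2B_k\subset B_{k+j_0}$ for all $k$.

\begin{lemma}\label{4l1}
If $q\in(1,2]$ and $0\le f\in L^q$, then $\|f\|_q\le b^{2j_0}(q-1)^{1/2}\|Mf\|_q$.
\end{lemma}

\begin{proof}
Let $\lambda>0$. For almost every $x$ with $f(x)>\lambda$, there is a largest $k(x)$ such that the
average of $f$ over $x+B_{k(x)}$ exceeds $\lambda$, and these integers are bounded above. By the
Vitali procedure, we find disjoint balls $x_i+B_{k_i}$, $k_i=k(x_i)$, such that the balls
$x_i+B_{k_i+j_0}$ cover almost all of $\{f>\lambda\}$. The average of $f$ over each larger ball is
at most $\lambda$, while $Mf>b^{-j_0}\lambda$ on each smaller ball. Thus
$$\int_{\{f>\lambda\}}f\le b^{j_0}\lambda\,|\{Mf>b^{-j_0}\lambda\}|.$$
Multiplying by $\lambda^{q-2}$ and integrating gives
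$\|f\|_q^q\le(q-1)b^{j_0(1+q)}\|Mf\|_q^q$, and the lemma follows.
\end{proof}

We are ready to prove the two theorems.

\begin{proof}[Proof of Theorem \ref{4t1}]
Let $q\in(1,2]$. The functions $\zeta_j*G$ are $K$-valued, lie in $\cb\cap L^q$, and tend to $G$
in $L^q$ as $j\to-\infty$. By Lemma \ref{2l3}, we may therefore assume that $G\in\cb\cap L^q$. Let
$$h:=|G|\quad\text{and}\quad u:=\Big\{\sum_{k\in\zz}[P_k(\psi_k*\ca(D)G)]^2\Big\}^{1/2}.$$
Then $\cd G\le u$. By Lemmas \ref{2l2} and \ref{2l1}, $\|Mu\|_q\le C_q\|\ca(D)G\|_q$.

Since $K$ contains no line, there is a real-linear functional $\ell$ with $|z|\le\ell(z)$ on $K$.
Thus $\varphi_k*h\le\ell(\varphi_k*G)$ for $0\le\varphi\in\cs$. Hence the averages of $h$ over
$x+B_k$ with $k\le0$ are $\ls\fm G(x)$. If $x\in B_0$, those with $k>0$ are $\ls Mh(0)$. So
Theorem \ref{3t1} and \eqref{2e1} give
$$\int_{B_0}Mh\ls Mh(0)+\|w\,\fm G\|_1\ls Mh(0)+\|wh\|_1+\|wu\|_1\ls Mh(0)+Mu(0).$$
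Apply this to $G(x+A^k\cdot)$, with the correspondingly dilated symbol, for all $x\in\rn$ and
$k\in\zz$. We obtain
$$M(Mh)\le C_1(Mh+Mu)\quad\text{on }\rn,$$
where $C_1$ does not depend on $q$. By Lemma \ref{4l1} with $f:=Mh\in L^q$,
$$\|Mh\|_q\le C_1b^{2j_0}(q-1)^{1/2}\big(\|Mh\|_q+\|Mu\|_q\big).$$
Choose $q_0\in(1,2]$ with $C_1b^{2j_0}(q_0-1)^{1/2}\le1/2$. For $q<q_0$, we get
$\|G\|_q\le\|Mh\|_q\le\|Mu\|_q$, as desired.
\end{proof}

\begin{proof}[Proof of Theorem \ref{4t2}]
Let $A:=2I$ and $\ca(\xi):=|\xi|^{-l}\cl(\xi)$. We argue in two steps.

\emph{Step 1.} We show that the conclusion of Theorem \ref{4t1} holds even if $K$ contains lines.
Let $V:=K\cap(-K)$ and $K':=K\cap V^\perp$. Then $K=V\oplus K'$, and $K'$ contains no line. Each
$\ca(\xi)$ is injective on $V$. So the orthogonal projection $\Pi(\xi)$ onto $[\ca(\xi)V]^\perp$
belongs to $\fs$, and so does the Moore--Penrose left inverse $\Xi(\xi)$ of $\ca(\xi)|_V$.

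Suppose that $e\in K'$ and $\Pi(\xi)\ca(\xi)e=0$. Then $\ca(\xi)(e-v)=0$ for some $v\in V$. Since
$e-v\in K$, we get $e=v$, and so $e=0$. By compactness, $\Pi\ca$ is nondegenerate on $K'$, unless
$K'=\{0\}$. Write a $K$-valued $G\in L^q$ as $G''+G'$, with $G''$ valued in $V$ and $G'$ valued in
$K'$. Then
$$(\Pi\ca)(D)G'=\Pi(D)\ca(D)G\quad\text{and}\quad G''=\Xi(D)\ca(D)(G-G').$$
By Theorem \ref{4t1} and Lemma \ref{2l3}, $\|G\|_q\ls\|\ca(D)G\|_q$ for $q\in(1,q_0)$.

\emph{Step 2.} We localize. Decrease $q_0$ so that $q_0\le n/(n-1)$ if $n\ge2$. Then finite
measures belong to $W^{-1,q}(\rn)$. Let $G\in C_c^\infty(\rn)$ be $K$-valued. Splitting
$G=\chi*G+(G-\chi*G)$ and using Step 1 and the Mikhlin theorem, we find that
\begin{equation}\label{4e1}
\|G\|_q\ls\|\ca(D)G\|_q\ls\|G\|_1+\|\cl G\|_{W^{-l,q}(\rn)}.
\end{equation}
Take $0\le\eta\in C_c^\infty(U)$ with $\eta=1$ on $U'$. Then
$\cl(\eta\mu)=\eta\cl\mu+\sum_{|\alpha|<l}\partial^\alpha(\eta_\alpha\mu)$ with smooth, compactly
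supported, matrix-valued $\eta_\alpha$. Therefore
$$\|\cl(\eta\mu)\|_{W^{-l,q}(\rn)}\ls\|\eta\cl\mu\|_{W^{-l,q}(\rn)}+|\mu|(U).$$
The first term on the right is $\ls\|\cl\mu\|_{W^{-l,q}(U)}$. It is also $\ls|\cl\mu|(U)$ when
$\cl\mu$ is a measure. Apply \eqref{4e1} to the convolutions of $\eta\mu$ with nonnegative
mollifiers, which are $K$-valued, and pass to the weak limit in $L^q$. The theorem is proved.
\end{proof}

\section{Singular integral characterizations of $H_X$}\label{s5}

We now turn to (Q2). Let $m=(m_1,\ldots,m_d)\in\fs$ be a column of scalar symbols. We say that
$m$ \emph{characterizes} $H_X$ if $\|f\|_{H_X}\sim\|m(D)f\|_X$ for all
$f\in\bigcup_{1<s<\infty}L^s(\rn)$, where infinite values are allowed. General distributions are
treated in Corollary \ref{6c2}. For $y,z\in\cc^d$, let
$|y\wedge z|^2:=|y|^2|z|^2-|\langle y,z\rangle|^2$.

\begin{theorem}\label{5t1}
Let $A$ be an expansive matrix and $m\in\fs$.
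\begin{enumerate}
\item[{\rm(i)}] Assume that $\inf_{\xi\ne0}|m(\xi)\wedge m(-\xi)|>0$. Then there exists
$r\in(0,1)$ such that, for any $f\in L^s$ with $s\in(1,\infty)$,
\begin{equation}\label{5e1}
\cm(m(D)f)\le CM_r(m(D)f)\quad\text{on }\rn.
\end{equation}
Moreover, $m$ characterizes $H_X$ whenever $p_->r$.
\item[{\rm(ii)}] Assume that $m(\At\cdot)=m$ and that $m$ characterizes $H^p_A(\rn)$ for some
$p\in(0,1]$. Then $m(\xi)$ and $m(-\xi)$ are linearly independent for every $\xi\ne0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{5t2}
For any expansive matrix $A$ and any $r\in(0,1)$, there exists a finite system $m$ of smooth
symbols, invariant under a power of $\At$, which satisfies \eqref{5e1} and characterizes $H_X$
whenever $p_->r$.
\end{theorem}

\begin{remark}\label{5r1}
If $m(\At\cdot)=m$, then, by compactness, the conclusion of (ii) is the hypothesis of (i). So the
condition is necessary and sufficient for $H^1_A(\rn)$. For symbols homogeneous of degree zero and
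$A=2I$, Theorem \ref{5t1} recovers results of \cite{j77,u82,u84}. For diagonal $A$ and $X=L^1$,
see also \cite{cg84}. For a fixed system, $r$ cannot in general be arbitrarily small, as Wolff's
examples \cite{w95} show for the classical Riesz transforms. We do not determine the best $r$.
\end{remark}

We use the following reduction twice. Let $r\in(r_0,1)$, and suppose that $F\in L^s$ satisfies
\begin{equation}\label{5e2}
\|w\,\fm(\zeta_j*F)\|_r\ls\|w(\zeta_j*F)\|_r\quad\text{for all }j.
\end{equation}
If $\|\varphi\|_{\cs_N}\le1$, then $|\varphi*G(0)|\ls\fm G$ on $B_0$ for any $G$. Let
$j\to-\infty$ in \eqref{5e2} and use \eqref{2e1} with $\tau:=\gamma r$. This gives
\begin{equation}\label{5e3}
|\varphi*F(0)|\ls\|wF\|_r\ls M_rF(0).
\end{equation}
Hence, if \eqref{5e2} holds uniformly for all the functions $F(x+A^{Jk}\cdot)$, where $x\in\rn$,
$k\in\zz$ and $J\ge1$ is fixed, then $\cm F\ls M_rF$ everywhere.

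The next lemma is a decomposition along a level set of the square function.

\begin{lemma}\label{5l1}
Let $F\in\cb$, $u:=w\,\cg F$, $\lambda>0$ and $\Omega:=\{u>\lambda\}$. Then $F=F'+F''$ with
$F',F''\in\cb$ such that, for any $q\in(r_0,\infty)$,
$$\|w\,\cg F'\|_q\ls\|u\mathbf 1_{\rn\setminus\Omega}\|_q\quad\text{and}\quad
\|w\,\cg F''\|_q\ls\|u\mathbf 1_\Omega\|_q.$$
\end{lemma}

\begin{proof}
Let $E_k:=\{y:\,|(y+B_k)\cap\Omega|\le|B_k|/2\}$. Put
$F':=\sum_{k\le0}\widetilde\Delta_k(\mathbf 1_{E_k}\Delta_kF)$ and $F'':=F-F'$. By \eqref{2e3},
$$\cg F'\ls\Big\{\sum_{k\le0}[P_k(\mathbf 1_{E_k}\Delta_kF)]^2\Big\}^{1/2}.$$
If $y=x-A^kv\in E_k$ and $z\in y+B_k$, then
$w(x)|\Delta_kF(y)|\ls\br{v}^\gamma w(z)P_k\Delta_kF(z)$. Average the $r_0$-th power of this
inequality over $z\in(y+B_k)\setminus\Omega$, and use \eqref{2e1} with $\tau:=(L-\gamma)r_0$. We
obtain
$$wP_k(\mathbf 1_{E_k}\Delta_kF)\ls M_{r_0}\big(\mathbf 1_{\rn\setminus\Omega}\,wP_k\Delta_kF\big).$$
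The first estimate now follows from Lemma \ref{2l1}(i). The second one is proved in the same way,
because $|(y+B_k)\cap\Omega|>|B_k|/2$ for $y\notin E_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{5t1}(i)]
Since $m$ is bounded, the hypothesis implies that $|m|\gs1$ and that the complex lines
$\cc m(\xi)$ and $\cc m(-\xi)$ are uniformly transversal. Let $\ca:=I-mm^*/|m|^2\in\fs$. Then
$|\ca(\xi)e|$ is the distance from $e$ to $\cc m(\xi)$. So $\ca$ is nondegenerate on $K=\cc^d$, and
$\ca m=0$.

Let $F\in\cb$ satisfy $\cd F=0$. With the notation of Lemma \ref{5l1}, put
$$\mathcal E(\lambda):=\lambda^{-1}\int_{\{u\le\lambda\}}u^2+\lambda^{1/2}\int_{\{u>\lambda\}}u^{1/2}.$$
Let $T$ be one of the sublinear operators $G\mapsto w|G|$, $G\mapsto w\,\cd G$ and
$G\mapsto w\,\cg G$. By Lemmas \ref{2l4} and \ref{5l1},
\begin{equation}\label{5e4}
\lambda^{-1}\int(TF')^2+\lambda^{1/2}\int(TF'')^{1/2}\ls\mathcal E(\lambda).
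\end{equation}
Since $t\le\min(t,\lambda)+t^2/\lambda$ and $\min(t,\lambda)\le(\lambda t)^{1/2}$ for $t\ge0$, it
follows that
$$\int TF'\le\int\min(TF,\lambda)+C\mathcal E(\lambda).$$
We use this for the first two choices of $T$. Theorem \ref{3t1}, applied to $F'$, then gives
$\int w\,\cg F'\ls\int\min(w|F|,\lambda)+\mathcal E(\lambda)$. Also,
$\min(u,\lambda)\le w\,\cg F'+(\lambda w\,\cg F'')^{1/2}$. By \eqref{5e4} again,
$$\int\min(u,\lambda)\le C_2\Big[\int\min(w|F|,\lambda)+\mathcal E(\lambda)\Big],$$
where $C_2$ is independent of $F$ and $\lambda$. Let $r\in[3/4,1)$. Multiply by $\lambda^{r-2}$ and
integrate over $(0,\infty)$. We have
$$\int_0^\infty\min(t,\lambda)\lambda^{r-2}\,d\lambda=\frac{t^r}{r(1-r)},\qquad
\int_0^\infty\mathcal E(\lambda)\lambda^{r-2}\,d\lambda=\Big(\frac1{2-r}+\frac1{r-1/2}\Big)\|u\|_r^r
\le5\|u\|_r^r.$$
Therefore
$$\|u\|_r^r\le C_2\|wF\|_r^r+5C_2(1-r)\|u\|_r^r.$$
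The left side is finite because $u\ls w$. Fix $r$ with $5C_2(1-r)\le1/2$. By Lemma \ref{2l4},
$\|w\,\fm F\|_r\ls\|u\|_r\ls\|wF\|_r$.

This estimate is uniform over the dilates of $\ca$. So \eqref{5e2} holds for all translates and
dilates of $m(D)f$, and \eqref{5e1} follows. Finally, $f=(m^*/|m|^2)(D)m(D)f$. If $p_->r$, then
Lemmas \ref{2l3} and \ref{2l1}(i) give
$$\|f\|_{H_X}\ls\|m(D)f\|_{H_X}\ls\|m(D)f\|_X\ls\|f\|_{H_X}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{5t1}(ii)]
Suppose that the conclusion fails at $\xi_0$. Replacing $\xi_0$ by $-\xi_0$ if necessary, we have
$e:=m(\xi_0)=c\,m(-\xi_0)$ for some $c\in\cc$. Fix $\varphi\in\cs$ such that $\widehat\varphi=1$
near $\xi_0$ and $\widehat\varphi$ is supported in $\{|\xi-\xi_0|\le|\xi_0|/2\}$. Let
$\varepsilon>0$ and $J\in\mathbb N$.

Let $u_0$ be the multiple of $\zeta(\delta x)e^{2\pi i\xi_0\cdot x}$ with $\|u_0\|_p=1$. Since
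$m(\xi_0+\delta D)\zeta\to e\zeta$ in $\cs$ as $\delta\to0$, we can arrange that
$\|m(D)u_0-eu_0\|_p^p\le\varepsilon$. For integers $0\ll k_1\ll\cdots\ll k_J$, let
$\xi_j:=(\At)^{k_j}\xi_0$ and
$$u_j:=u_{j-1}[1+\cos(2\pi\xi_j\cdot x)],\qquad
f:=u_0+\frac12\sum_{j=1}^Ju_{j-1}\big(e^{2\pi i\xi_j\cdot x}+c\,e^{-2\pi i\xi_j\cdot x}\big).$$
As $k_j\to\infty$, the function $m(\pm\xi_j+\cdot)=m(\pm\xi_0+(\At)^{-k_j}\cdot)$ tends to
$m(\pm\xi_0)$ in $C^\infty$ near the spectrum of $u_{j-1}$. So, if the $k_j$ grow fast enough, then
$$\|m(D)f-eu_J\|_p^p\le2\varepsilon\quad\text{and}\quad
\varphi_{-k_j}*f=\tfrac12u_{j-1}e^{2\pi i\xi_j\cdot x}\quad(1\le j\le J).$$
In particular, $\cm f\gs\max_{j<J}|u_j|$.

Let $Q_j:=\prod_{i\le j}(1+\cos2\pi\theta_i)$, where the $\theta_i$ are independent and uniform on
$[0,1)$, and $Q_0:=1$. By the Riemann--Lebesgue lemma, we may also require that
$\|u_J\|_p^p$ and $\|\max_{j<J}|u_j|\|_p^p$ differ by at most $\varepsilon$ from $\ee Q_J^p$ and
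$\ee\max_{j<J}Q_j^p$, respectively. Since $m$ characterizes $H^p_A(\rn)$, letting
$\varepsilon\to0$ gives
$$\ee\max_{j<J}Q_j^p\ls\ee Q_J^p\quad\text{uniformly in }J.$$
If $p<1$, the right side tends to $0$, while the left side is at least $1$. If $p=1$, the right
side equals $1$. But $Q_j\to0$ almost surely and $\ee Q_j=1$, so $\sup_jQ_j$ is not integrable.
Both cases are contradictory.
\end{proof}

For Theorem \ref{5t2}, we recall a standard fact on analytic martingales, with its short proof.

\begin{lemma}\label{5l2}
Let $r\in(0,1)$ and $Z:=d_0+\sum_{j=1}^td_je^{2\pi i\theta_j}$, where the $\theta_j$ are as above,
$d_0$ is constant, and $d_j$ is a bounded function of $\theta_1,\ldots,\theta_{j-1}$. Then
$\ee(\sum_j|d_j|^2)^{r/2}\le C_r\ee|Z|^r$.
\end{lemma}

\begin{proof}
Let $Z_j$ be the partial sums, $Z_{-1}:=0$ and $Z^*:=\max_j|Z_j|$. By subharmonicity,
$|Z_j|^{r/2}$ is a submartingale. So $\ee(Z^*)^r\le4\ee|Z|^r$ by Doob's inequality. The sequence
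$V_j:=\max_{i\le j}(|Z_{i-1}|+|d_i|)$ is predictable, and $|Z_j|\le V_j\le V_t\le3Z^*$. Stopping
just before $V_j$ exceeds $\lambda$, we obtain
$$\mathbb P\Big(\sum_j|d_j|^2>\lambda^2\Big)\le\mathbb P(V_t>\lambda)+\lambda^{-2}\ee\min(V_t,\lambda)^2.$$
It remains to integrate against $\lambda^{r-1}\,d\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{5t2}]
Take $r_0<r$. Let $\delta\in(0,1/(2R))$ be chosen below, and fix $J$ with $\sigma^J\le\delta$. We
proceed in two steps.

\emph{Step 1.} Let $1\le|\xi_0|\le\|A\|$, and let $F\in\cb$ have spectrum in the closure of
$$\Sigma(\xi_0):=\bigcup_{j\in\zz}(\At)^{Jj}(\xi_0+\delta B_0).$$
We show that $\|w\,\fm F\|_r\ls\|wF\|_r$ if $\delta$ is small. All constants in this step are
independent of $\delta$, $J$ and $\xi_0$.

Write $F=\sum_{j=0}^tf_j$. Here $f_j$, for $j\ge1$, has spectrum in the closure of
$(\At)^{Jj}(\xi_0+\delta B_0)$, and $f_0$ collects the remaining frequencies. These functions, with
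$f_j$ placed at the index $-Jj$, form an admissible sequence. Put
$S:=\|w(\sum_j|f_j|^2)^{1/2}\|_r<\infty$. By Lemma \ref{2l4}, it suffices to show that
$S\ls\|wF\|_r$.

Let $v:=\xi_0/|\xi_0|^2$. For $\theta\in[0,1)^t$, let $y_j:=\sum_{i=j}^t\theta_iA^{-Ji}v$, so that
$|y_1|\le2\delta$. Define
$$e_0:=f_0(\cdot-y_1)-f_0\quad\text{and}\quad e_j:=e^{2\pi i\theta_j}f_j(\cdot-y_j)-f_j\quad(j\ge1).$$
We claim that
\begin{equation}\label{5e5}
\Big\|w\sum_je_j\Big\|_r+\Big\|w\Big(\sum_j|e_j|^2\Big)^{1/2}\Big\|_r\ls\delta S.
\end{equation}
First, $|e_0|\ls\delta P_0f_0$, since $\nabla f_0=\nabla\widetilde\chi_{-1}*f_0$ for a suitable
fixed Schwartz function in place of $\widetilde\chi$ if necessary, namely one whose Fourier
transform equals $1$ on $\{|\xi|\le R\}$. For $j\ge1$, write
$f_j(x)=e^{2\pi i[(\At)^{Jj}\xi_0]\cdot x}g_j(x)$ and $y_j=A^{-Jj}z$. Then $z=\theta_jv+z'$ with
$|z'|\le2\delta$. Let $E:=\delta^{-1}A^{-Jj}$, so that $\|E\|\le1$. The function
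$U(s):=g_j(x-Es)$ has spectrum in the closed unit ball. Since $\xi_0\cdot v=1$,
$$|e_j(x)|=|e^{-2\pi i\xi_0\cdot z'}U(\delta z)-U(0)|\ls\delta\sup_s|U(s)|\br{s}^{-L}.$$
By Lemma \ref{2l2}, $w|e_j|\ls\delta M_{r_0}^\delta(wf_j)$. Lemmas \ref{2l1}(i) and \ref{2l4} now
give \eqref{5e5}, because the $e_j$ also form an admissible sequence.

For fixed $x$, the function
$$Z(x,\theta):=f_0(x)+\sum_{j=1}^tf_j(x+y_1-y_j)e^{2\pi i\theta_j}$$
has the form considered in Lemma \ref{5l2}, since $y_1-y_j$ depends only on
$\theta_1,\ldots,\theta_{j-1}$. Integrate the conclusion of that lemma against $w(x)^r\,dx$. Then,
for each $\theta$, replace $x$ by $x-y_1$, which changes $w$ by a bounded factor. We arrive at
$$\ee\Big\|w\Big(\sum_j|f_j+e_j|^2\Big)^{1/2}\Big\|_r^r\ls\ee\Big\|w\Big(F+\sum_je_j\Big)\Big\|_r^r.$$
By \eqref{5e5}, $S^r\ls\|wF\|_r^r+\delta^rS^r$. This proves the assertion of Step 1 for small
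$\delta$, which we now fix.

\emph{Step 2.} We construct the system. Choose finitely many points $\xi_i$ in the annulus
$\{1\le|\xi|\le\|A\|\}$ and functions $0\le\eta_i\in C_c^\infty(\xi_i+\delta B_0)$ whose sum is
positive on that annulus. Every orbit of $\At$ in $\rn\setminus\{0\}$ meets the annulus. For
$0\le l<J$, let
$$m_{i,l}(\xi):=\frac{\sum_{k\in l+J\zz}\eta_i((\At)^k\xi)}{\sum_{i'}\sum_{k\in\zz}\eta_{i'}((\At)^k\xi)}.$$
These symbols are smooth, invariant under $(\At)^J$, and have sum $1$. Moreover, $m_{i,l}$ is
supported in $(\At)^{-l}\Sigma(\xi_i)$, and $\Sigma(\xi_i)$ is invariant under $(\At)^J$. After a
dilation by a power of $A$, Step 1 and the reduction \eqref{5e2}--\eqref{5e3} give
$\cm(m_{i,l}(D)f)\ls M_r(m_{i,l}(D)f)$. This implies \eqref{5e1}. Since
$f=\sum_{i,l}m_{i,l}(D)f$, the last claim follows from Lemmas \ref{2l1}(i) and \ref{2l3}.
\end{proof}

\section{Some applications}\label{s6}

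We begin with two classical operators. For the row-wise curl, the wave cone consists of the
matrices of rank at most one. For the row-wise divergence of $n\times n$ matrices, it consists of
the singular matrices. Theorem \ref{4t2} therefore gives the following result.

\begin{corollary}\label{6c1}
Let $n\ge2$ and let $U\subset\rn$ be open.
\begin{enumerate}
\item[{\rm(i)}] For any closed convex cone $K\subset\rr^{d\times n}$ containing no matrix of rank
one, there exists $q>1$ such that every $u\in BV_{\rm loc}(U;\rr^d)$ with $K$-valued $Du$ belongs
to $W^{1,q}_{\rm loc}(U;\rr^d)$.
\item[{\rm(ii)}] For any closed convex cone $K\subset\rr^{n\times n}$ whose nonzero elements are
invertible, there exists $q>1$ such that every $K$-valued Radon measure on $U$ whose divergence is
a Radon measure belongs to $L^q_{\rm loc}(U)$. The matrices need not be symmetric.
\end{enumerate}
\end{corollary}

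Next, every expansive matrix has a system of $n$ Riesz transforms. The square of a real invertible
matrix has a real logarithm, so $(\At)^2=e^P$ with $P$ real. The eigenvalues of $P$ have positive
real parts. By Lyapunov's theorem, there is a centered ellipsoid which each orbit
$\{e^{tP}\xi\}_{t\in\rr}$, $\xi\ne0$, crosses exactly once, and transversally. Denote the crossing
point by $\rho(\xi)=(\rho_1(\xi),\ldots,\rho_n(\xi))$. Then $\rho$ is smooth, odd and invariant
under $(\At)^2$, and $|\rho|\sim1$. Hence $m:=(1,\rho_1,\ldots,\rho_n)$ satisfies the hypothesis of
Theorem \ref{5t1}(i). In case (b) of Definition \ref{2d1}, one may take
$\rho_j(\xi):=\xi_j/t^{a_j}$, where $t>0$ solves $\sum_j\xi_j^2t^{-2a_j}=1$.

Finally, we state the characterization for distributions and its dual form. Recall from \cite{b03}
that the dual of $H^1_A(\rn)$ is the anisotropic space ${\rm BMO}_A(\rn)$.

\begin{corollary}\label{6c2}
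Let $m\in\fs$ characterize $H_X$, and let $\varphi\in\cs$ have integral $1$.
\begin{enumerate}
\item[{\rm(i)}] A distribution $f\in\cs'$ belongs to $H_X$ if and only if there is an
$s\in(1,\infty)$ such that $\varphi_k*f\in L^s$ for all $k$, and
$\sup_k\|m(D)(\varphi_k*f)\|_X<\infty$. This supremum is then comparable to $\|f\|_{H_X}$.
\item[{\rm(ii)}] Let $X=L^1$. If $f\in L^1$ and each $m_j\widehat f$ coincides on
$\rn\setminus\{0\}$ with the Fourier transform of a finite measure, then $f\in H^1_A(\rn)$.
Moreover, each $g\in{\rm BMO}_A(\rn)$ can be written as $\sum_{j=1}^dm_j(D)^{\rm t}g_j$ with
$\sum_j\|g_j\|_\infty\ls\|g\|_{{\rm BMO}_A}$. Here $m_j(D)^{\rm t}$ is the transpose of
$m_j(D):H^1_A(\rn)\to L^1(\rn)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $f\in H_X$. Then $|\varphi_k*f(x)|\ls\inf_{x+B_k}\cm f$. So $\varphi_k*f\in L^s$ for any $s>1$
that exceeds all the exponents of $X$. The symbols $\widehat\varphi((\At)^k\cdot)m$ lie in $\fs$
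uniformly in $k$. Hence \eqref{2e4} and Lemma \ref{2l1} give
$\|m(D)(\varphi_k*f)\|_X\ls\|f\|_{H_X}$. Conversely,
$\cm f\le\liminf_{k\to-\infty}\cm(\varphi_k*f)$, and Fatou's lemma completes the proof of (i).

The first assertion of (ii) follows from (i) with $s=2$, since convolution with $\varphi_k$ maps
finite measures boundedly into $L^1$, uniformly in $k$. For the second one, $m(D)$ extends by
density to an isomorphism of $H^1_A(\rn)$ onto a closed subspace of $L^1(\rn;\cc^d)$, and the
Hahn--Banach theorem applies.
\end{proof}

\end{document}
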